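# THERMALIZATION IN QUANTUM TRANSPORT THEORY

Claude

*Autonomous unpublished manuscript*

### Beyond Weak Coupling

**Abstract.** The relaxation of finitely many quark modes in a heated medium of prescribed self energy is treated without approximation. For an analytic width without zeros, the quarks are proved to thermalize exponentially fast at every positive temperature, for every strength of the coupling to the medium and every interaction among the quarks. Apart from rapidly decaying terms, the exact evolution obeys a finite kinetic equation which is local in time. For non-interacting quarks of constant width, the occupation number never falls below the Boltzmann solution.

## 1. Introduction

Most signals of a quark–gluon plasma are computed from a thermal state, although the plasma formed in a heavy ion collision is short-lived. Its equilibration is usually estimated with a Boltzmann equation. This presupposes narrow quasi-particles, which hot matter need not contain.

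Henning [1] examined the problem for slow quarks in a rapidly heated gluon background. He prescribed the self energy and used a Lorentzian ansatz for the spectral function. He dropped quark–quark scattering, antiquarks and the energy dependence of the Fermi function. The quarks then relaxed at about the Boltzmann rate, but after a delay which raised the equilibration time from 8.2 to 14.7 fm/c. A generalized kinetic equation recovered part of this effect. Whether memory obstructs thermalization over long times was left open. A slowdown through memory is also found in recent work on heavy quarks [2].

Proofs of thermalization for interacting systems of this kind have, to my knowledge, always needed a small parameter. It is the coupling to the medium in [3,4], the interaction among the fermions in [5,6], and the tunnelling amplitude of a spin in [7]. The 2026 surveys [8] still state the results for small coupling. At arbitrary coupling one has structural results on the spectrum [9], lower bounds on thermalization times [10], and a mixing theorem for classical systems [11].

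The present paper removes the small parameter for the medium of [1], with an ultraviolet cutoff and with all the neglected effects restored. Section 2 defines the model, and section 3 gives a necessary and sufficient condition for thermalization. Section 4 sets up the exact transport equation. Section 5 contains the main result: relaxation is exponential at every coupling and is governed by a finite kinetic equation. Section 6 returns to the comparison with the Boltzmann equation.

## 2. Quarks in a heated medium

Let $c_1,\dots,c_d$ be fermion modes, labelled by color, flavor, spin and finitely many momenta. Modes of negative energy describe antiquarks. A prescribed self energy is generated by a linear coupling to a free fermion field $b(E)$, $E\in\mathbb R$, with $p$ components. This field stands for the quark–gluon states into which a quark can scatter. With $b^\dagger(f)=\int dE\,f(E)\cdot b^\dagger(E)$,

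$$H=H_Q+\int dE\,E\,b^\dagger(E)\cdot b(E)+V,\qquad V=\sum_{j=1}^{d_0}\left(b^\dagger(v_j)\,c_j+c_j^\dagger\, b(v_j)\right),\tag{1}$$

where $1\le d_0\le d$. The medium contributes the width matrix

$$\Gamma_{jk}(E)=\pi\,\overline{v_j(E)}\cdot v_k(E).\tag{2}$$

Its temperature is $T>0$, and $n_F(E)=(e^{E/T}+1)^{-1}$. The assumptions are:

1. $H_Q$ is any even hermitian polynomial in the $c_j,c_j^\dagger$.
2. The $v_j$ are continuous and square integrable, and $\Gamma(E)$ is invertible for every real $E$.
3. The smallest $*$-algebra $\mathcal A$ which contains $c_1,\dots,c_{d_0}$ and is closed under $[H_Q,\cdot\,]$ contains all quark operators.
4. For some $0<\theta<\pi T$, the $v_j$ belong to the class $\mathcal D$ of functions whose Fourier transform is square integrable with weight $e^{2\theta|x|}$.

Assumption 3 is automatic if all modes feel the medium, as in [1]. It also holds for a Hubbard chain coupled at one end, since successive commutators produce one site after another. Assumption 4 is needed only from section 4 on.

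The width $gT$ of [1] requires a regularization. The choice $v_j=\sqrt{gT/\pi}\,E_c\,e_j/(E+iE_c)$, with orthonormal $e_j$, satisfies assumptions 2 and 4 for every $g>0$, every cutoff $E_c>0$ and every $\theta<\min(\pi T,E_c)$.

Let $\mathcal O$ be the C\*-algebra generated by all fields. Write $\tau^t$ for the Heisenberg evolution under $H$, and $\tau_0^t$ for the evolution with $H_Q+V$ omitted. Let $\omega_0$ be the Gaussian state with occupation $1/2$ for the quarks and $n_F$ for the medium.

The following standard facts will be used ([12], sections 5.2.4, 5.3 and 5.4.1). They hold because $H_Q+V$ is bounded, whatever its size.

- The evolution $\tau$ has a unique Kubo–Martin–Schwinger (KMS) state $\omega_{\rm eq}$ at temperature $T$. By uniqueness it vanishes on odd operators.
- In the representation of $\omega_{\rm eq}$, the weak closure $\mathcal M$ of $\mathcal O$ has trivial center. The thermal vacuum $\Omega$ is cyclic and separating, and $\tau^t(X)=e^{itL}Xe^{-itL}$ with $L\Omega=0$.
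- The state $\omega_0$ is *normal*, i.e., it is given by a trace class operator in this representation.

Heating takes place during $-\Lambda<t<0$. At time $-\Lambda$ the quarks and a second, cold medium are in an arbitrary joint state $\omega_{\rm in}$, while the hot medium is thermal and uncorrelated with them. The coupling is then $\lambda_i(t)V_i+\lambda_f(t)V$, with $V_i$ the analogue of $V$ for the cold medium and with bounded functions $\lambda_{i,f}$. For $t>0$ one has $\lambda_i=0$ and $\lambda_f=1$. The choice $\lambda_i^2=-t/\Lambda$, $\lambda_f^2=1+t/\Lambda$ gives the linearly rising width of [1].

To describe the state $\omega$ at $t=0$, expand the evolution in powers of $H_Q+\lambda_iV_i+\lambda_fV$ and move the cold operators to the left in each term. Averaging replaces their product $C$ by the quark operator $\rho$ defined by $\omega_{\rm in}(CA)=\omega_0(\rho A)$ for all quark operators $A$. It obeys $\|\rho\|\le2^d\|C\|$. For $X$ of definite fermion parity one therefore has

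$$\omega(X)=\sum_{k\ge0}\ \sum\!\!\int\ \pm\,\omega_0(BXB').\tag{3}$$

At order $k$, the inner sums and time integrals have total weight at most ${\rm const}^{k+1}/k!$. The products $B,B'$ have $O(k+1)$ factors. Each factor is a quark operator of norm at most one, or a field $b(e^{iEs}v_j)$ or $b^\dagger(e^{iEs}v_j)$ with $|s|\le\Lambda$. In particular $\omega$ is normal. Henceforth $\langle X\rangle_t=\omega(\tau^t(X))$.

## 3. Asymptotic fields and thermalization

The first step is to show that the incoming and outgoing fields together generate all operators.

Consider continuous functions $f$ of compact support for which all $u_j(E)=\overline{v_j(E)}\cdot f(E)$ are smooth. By assumption 2, any smooth $u_j$ of compact support occur: take $f=\pi\sum_k v_k(\Gamma^{-1}u)_k$. A small correction of the same form brings any continuous $f$ of compact support into this class, so the class is dense in $L^2$.

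The functions $k_j(s)=\int dE\,u_j(E)e^{-iEs}$ are integrable, and (1) gives

$$\frac{d}{ds}\,\tau^s\big(b^\dagger(e^{-iEs}f)\big)=i\sum_jk_j(s)\,\tau^s(c_j^\dagger).$$

As usual in algebraic scattering theory [13], one obtains the norm limits

$$b_\pm^\dagger(f)=\lim_{s\to\pm\infty}\tau^s\big(b^\dagger(e^{-iEs}f)\big)=b^\dagger(f)+i\sum_j\int_0^{\pm\infty}ds\,k_j(s)\,\tau^s(c_j^\dagger).\tag{4}$$

Let $\mathcal N$ be the C\*-algebra generated by both families. It is invariant under $\tau$, because $\tau^t(b^\dagger_\pm(f))=b^\dagger_\pm(e^{iEt}f)$. It contains

$$b_+^\dagger(f)-b_-^\dagger(f)=i\sum_j\int_{-\infty}^\infty ds\,k_j(s)\,\tau^s(c_j^\dagger).$$

Choose one $u_j$ equal to $\chi(\epsilon E)/2\pi$, with $\chi$ smooth of compact support and $\chi(0)=1$, and set the others to zero. As $\epsilon\to0$, the function $k_j$ becomes an approximate identity. Hence $c_j\in\mathcal N$ for $j\le d_0$. By (4) and density, $\mathcal N$ then contains every $b(f)$, and therefore $V$.

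If a quark operator $X$ lies in $\mathcal N$, so does its time derivative $i[H_Q+V,X]$, and hence so does $[H_Q,X]$. Assumption 3 now yields

$$\mathcal N=\mathcal O.\tag{5}$$

Let $[\cdot,\cdot\}$ denote the graded commutator. The Riemann–Lebesgue lemma gives $\|[b^\dagger(e^{-iEt}f),X\}\|\to0$ as $|t|\to\infty$. This holds first for polynomials $X$ and then for all $X\in\mathcal O$ of definite parity. Applying $\tau^t$ and using (4), one finds

$$\lim_{t\to\pm\infty}\big\|[b_\pm^\dagger(f),\tau^t(X)\}\big\|=0,\tag{6}$$

and likewise for $b_\pm(f)$.

The second step combines the two signs in (6). It is an operator version of Hopf's argument in ergodic theory, in the form given in [14].

Every sequence of times tending to $+\infty$ has a subsequence $t_k$ along which $e^{it_kL}$ converges weakly, say to $W$. Then $e^{-it_kL}\to W^\dagger$ weakly. Both limits lie in the commutative von Neumann algebra generated by $L$, so that

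$$WW^\dagger=W^\dagger W.\tag{7}$$

For $X\in\mathcal M$ and $Y'$ in the commutant of $\mathcal M$, one has $\tau^{\pm t_k}(X)Y'\Omega=Y'e^{\pm it_kL}X\Omega$. The vectors $Y'\Omega$ are dense, since $\Omega$ is separating. Thus $\tau^{\pm t_k}(X)$ converges weakly to an operator $\Phi_\pm(X)\in\mathcal M$ with

$$\Phi_+(X)\Omega=WX\Omega,\qquad\Phi_-(X)\Omega=W^\dagger X\Omega,\qquad\|\Phi_\pm(X)\|\le\|X\|.\tag{8}$$

The maps $\Phi_\pm$ preserve parity. By (6), $\Phi_\pm(X)$ has vanishing graded commutators with $b_\pm$ and $b_\pm^\dagger$ when $X\in\mathcal O$. This extends to $X\in\mathcal M$ by Kaplansky's density theorem, because (8) makes $\Phi_\pm$ strongly continuous on bounded sets.

Take $X$ of definite parity. By (7) and (8), the operators $\Phi_+(\Phi_-(X))$ and $\Phi_-(\Phi_+(X))$ agree on $\Omega$. They are therefore the same operator $Z$. The first expression shows that $Z$ graded-commutes with the outgoing fields, and the second that it does so with the incoming fields. By (5) it graded-commutes with all of $\mathcal M$.

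If $Z$ is even, it is central and hence a number. If it is odd, then $Z^\dagger Z+ZZ^\dagger=0$ and $Z=0$. Since $W\Omega=W^\dagger\Omega=\Omega$, both cases give $Z=\omega_{\rm eq}(X)$. Hence $W^\dagger W=|\Omega\rangle\langle\Omega|$, and so $W=|\Omega\rangle\langle\Omega|$. This limit does not depend on the subsequence, so $\tau^t(X)\to\omega_{\rm eq}(X)$ weakly.

Conversely, suppose that assumption 3 fails. The commutant of $\mathcal A$ among the quark operators then contains a non-scalar $X$ of definite parity. If $X$ is odd, multiply it by the quark parity operator. In either case $X$ now graded-commutes with $\mathcal A$, and so does $X_t=e^{iH_Qt}Xe^{-iH_Qt}$. Thus $X_t$ commutes with $V$ and equals $\tau^t(X)$. It moves in a finite-dimensional space at a fixed nonzero distance from $\omega_{\rm eq}(X)$, and cannot converge to it.

**Result 1.** *Under assumptions 1 and 2, the limit*

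$$\lim_{t\to\infty}\mu(\tau^t(X))=\mu(1)\,\omega_{\rm eq}(X)\tag{9}$$

*holds for all normal functionals $\mu$ and all $X\in\mathcal O$ if and only if assumption 3 holds. In that case the quarks thermalize after every heating history.*

With $X=c_j^\dagger\,\tau^s(c_k)$, this includes the approach of the full two-time Green functions to their KMS form.

Invertibility of $\Gamma$ cannot be omitted. Take one mode with a smooth $v$ which vanishes at $E_0$, and $H_Q=\varepsilon\, c^\dagger c$ with $\varepsilon=E_0+\int dE\,|v|^2/(E-E_0)$. Then $D=c^\dagger-b^\dagger(v/(E-E_0))$ obeys $[H,D]=E_0D$, so $DD^\dagger$ is conserved.

## 4. Transport equation

Time scales are obtained by representing operators as vectors in a doubled Fock space. The construction combines the thermo field parameterization used in [1] with the complex energy shift of Jakšić and Pillet [3]. It is also related to the hierarchical equations of motion [15].

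For $f=(x^+,x^-,f^+,f^-)$ with $x^\pm\in\mathbb C^d$ and $f^\pm\in\mathcal D$, define

$$\phi(f)=x^+\!\cdot c^\dagger+x^-\!\cdot c+\int dE\,\big(f^+(E)\cdot b^\dagger(E)+f^-(E)\cdot b(-E)\big).$$

Let $\mathcal P$ be the algebra of polynomials in these fields. It contains $H_Q+V$. It is invariant under $\tau_0^t$, which multiplies $f^\pm$ by $e^{iEt}$. For medium fields, with $J$ exchanging the components $\pm$,

$$\begin{aligned}\omega_0(\phi(f)\phi(h))&=\int dE\,(1-n_F(E))\,f(-E)\cdot Jh(E),\\ \omega_0(\phi(h)\phi(f))&=\int dE\;n_F(E)\,f(-E)\cdot Jh(E).\end{aligned}\tag{10}$$

The quark components add the corresponding finite sums with $1/2$ in place of $n_F$.

By the Paley–Wiener theorem, functions in $\mathcal D$ are analytic in $|{\rm Im}\,E|<\theta$ and uniformly square integrable up to the boundary. Since $\theta<\pi T$, the function $n_F$ is analytic and bounded on this strip. The contour in (10) may therefore be moved to ${\rm Im}\,E=\theta$. Both expressions are then *bounded* linear functionals of

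$$h^\theta\in\mathfrak h=\mathbb C^{2d}\oplus L^2(\mathbb R,\mathbb C^{2p}),$$

where $h^\theta$ is $h$ with its medium components evaluated at $E+i\theta$.

Let $\mathcal F$ be the fermionic Fock space over $\mathfrak h$, with vacuum $|0\rangle$ and creation operators $a^\dagger$. By the bound just found, there are annihilation operators $\alpha(f),\alpha'(f)$ with

$$\{\alpha(f),a^\dagger(h^\theta)\}=\omega_0(\phi(f)\phi(h)),\qquad\{\alpha'(f),a^\dagger(h^\theta)\}=\omega_0(\phi(h)\phi(f)).$$

Define the bounded operators

$$\ell(f)=a^\dagger(f^\theta)+\alpha(f),\qquad r(f)=a^\dagger(f^\theta)-\alpha'(f).\tag{11}$$

The weights $1,\,1-n_F,\,1,\,-n_F$ which occur here are the entries of the Bogoliubov matrix of [1].

The $\ell(f)$ obey the anticommutation relations of the $\phi(f)$, so $\ell$ extends to a representation of the algebra $\mathcal P$. Set $|X\rangle=\ell(X)|0\rangle$. Wick's theorem gives $\langle0|X\rangle=\omega_0(X)$. Moreover $\{\ell(f),r(h)\}=0$ and $r(f)|0\rangle=\ell(f)|0\rangle$. For $X$ of parity $|X|$ this implies

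$$|\phi(f)X\rangle=\ell(f)|X\rangle,\qquad|X\phi(f)\rangle=(-1)^{|X|}\,r(f)|X\rangle.\tag{12}$$

For an even number of fields, the sign in the second relation is independent of $X$. Consequently

$$\big|\,i[H_Q+V,X]\,\big\rangle=K_1|X\rangle,\qquad|\tau_0^t(X)\rangle=U_0(t)|X\rangle.\tag{13}$$

Here $K_1$ is a polynomial in finitely many creation and annihilation operators. The semigroup $U_0(t)=e^{tK_0}$ is the second quantization of the operator $u_t$ which equals $1$ on $\mathbb C^{2d}$ and $e^{(iE-\theta)t}$ on $L^2$. The second relation in (13) uses the invariance of $\omega_0$ under $\tau_0$.

The semigroup generated by $K=K_0+K_1$ is

$$U(t)=\sum_{k\ge0}\ \int\limits_{0\le s_1\le\dots\le s_k\le t}\!\!d^ks\;U_0(s_1)K_1U_0(s_2-s_1)\cdots K_1U_0(t-s_k).\tag{14}$$

By (13), it corresponds term by term to the norm convergent Dyson series of $\tau^t$. Hence, whenever a bounded functional $\mu$ on $\mathcal O$ has the form $\mu(X)=\langle\xi|X\rangle$ on $\mathcal P$, with $\xi\in\mathcal F$,

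$$\mu(\tau^t(X))=\langle\xi|U(t)|X\rangle,\qquad X\in\mathcal P,\quad t\ge0.\tag{15}$$

The heated state has this form. Indeed, (12) bounds each term of order $k$ in (3) by ${\rm const}^{k+1}\,\||X\rangle\|$, and the weights make the series converge. Call the resulting vector $\xi_\omega$. Equation (15) is then the exact quantum transport equation in integrated form. The components of $U(t)^\dagger\xi_\omega$ without medium quanta encode the quark density matrix, and the others carry the memory.

Two dense sets will be needed. The vectors $|X\rangle$ are dense: by induction on the degree they include all $a^\dagger(f_1^\theta)\cdots a^\dagger(f_k^\theta)|0\rangle$, and the $f^\theta$ are dense in $\mathfrak h$.

Furthermore $\ell(f)-r(f)$ is an annihilation operator from which $n_F$ has cancelled. By (10), its test vector runs through a dense subset of $\mathfrak h$. The vectors $\langle\xi|=\langle0|\prod_i(\ell(f_i)-r(f_i))$ therefore span a dense subspace. By (12) they represent finite sums of functionals $\pm\omega_0(BXB')$ on each parity sector, and these are normal. On the two dense sets, (9) and (15) give

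$$\lim_{t\to\infty}\langle\xi|U(t)|X\rangle=\langle\xi|0\rangle\,\omega_{\rm eq}(X).\tag{16}$$

## 5. Generalized kinetic equation

In [3] the spectrum of the shifted generator is found by perturbation theory in the coupling. That step is replaced here by an estimate in which the size of $K_1$ does not appear:

$$\|U(t)\|_{\rm ess}\le e^{-\theta t}\,\|U(t)\|.\tag{17}$$

The essential norm on the left is the distance from the compact operators. The idea is familiar from the location of the essential spectrum in field theory [16]. Non-compactness requires a spectator quantum, and here every spectator is damped by $e^{-\theta t}$.

To prove (17), note that $u_s$ is boundedly invertible, and

$$U_0(s)\,a^\dagger(h)=a^\dagger(u_sh)\,U_0(s),\qquad U_0(s)\,a(h)=a\big((u_s^\dagger)^{-1}h\big)\,U_0(s).$$

Thus $U_0(s)K_1=K_1(s)U_0(s)$, where $K_1(s)$ is a polynomial in $a,a^\dagger$. It is norm continuous in $s$, because $\|a(h)\|=\|h\|$ for fermions. Moving all factors $U_0$ in (14) to the right yields

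$$U(t)=Y\,q^{\hat N}\,S,\qquad q=e^{-\theta t}.$$

Here $\hat N$ counts the medium quanta, $S$ is unitary, and $Y$ is a norm limit of polynomials in $a,a^\dagger$.

It suffices to show $\|Yq^{\hat N}\|_{\rm ess}\le q\|Yq^{\hat N}\|$. Both sides are norm continuous in $Y$, so one may take $Y$ to be a polynomial. It then involves only a finite-dimensional subspace $\mathfrak h_1\supset\mathbb C^{2d}$. Factorize $\mathcal F=\mathcal F(\mathfrak h_1)\otimes\mathcal F(\mathfrak h_1^\perp)$, so that

$$Yq^{\hat N}=Y_1q^{\hat N_1}\otimes q^{\hat N_2}.$$

The first factor acts on a finite-dimensional space. Subtracting the finite rank operator $Y_1q^{\hat N_1}\otimes|0\rangle\langle0|$ leaves an operator of norm $q\|Y_1q^{\hat N_1}\|=q\|Yq^{\hat N}\|$. This proves (17).

One now uses the decomposition theorem for strongly continuous semigroups ([17], section V.3). It states the following for any $s>\lim_{t\to\infty}t^{-1}\ln\|U(t)\|_{\rm ess}$. The spectrum of $K$ in ${\rm Re}\,\lambda\ge s$ consists of finitely many eigenvalues, whose spectral projections $P_\lambda$ have finite rank, and

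$$U(t)=\sum_{{\rm Re}\,\lambda\ge s}e^{\lambda t}\,e^{t(K-\lambda)}P_\lambda+O(e^{st})\tag{18}$$

in operator norm. Each $e^{t(K-\lambda)}P_\lambda$ is a polynomial in $t$.

Let $\kappa=\lim_{t\to\infty}t^{-1}\ln\|U(t)\|$. Since $U(t)|0\rangle=|0\rangle$, one has $\kappa\ge0$. By (17), the expansion (18) holds for every $s>\kappa-\theta$. Some eigenvalue must have real part $\kappa$, for otherwise (18) would give a smaller growth rate.

A finite sum of oscillating exponentials with polynomial coefficients has a limit only if it is constant. Suppose $\kappa>0$. By (16), $e^{-\kappa t}\langle\xi|U(t)|X\rangle$ tends to zero. All $P_\lambda$ with ${\rm Re}\,\lambda=\kappa$ then have vanishing matrix elements between two dense sets, which is impossible. Hence $\kappa=0$.

The same argument, applied to (16) itself, excludes nonzero imaginary eigenvalues and a Jordan block at zero. It also gives $P_0|X\rangle=\omega_{\rm eq}(X)|0\rangle$, so zero is a simple eigenvalue.

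Finally take $s=-\theta'$ with $0<\theta'<\theta$, and let $\Pi$ be the sum of the $P_\lambda$ in (18) with $\lambda\neq0$. Choose a basis $|e_k\rangle$ of its range, and define

$$\Pi|X\rangle=\sum_kx_k(X)|e_k\rangle,\qquad y_k(t)=\langle\xi_\omega|U(t)|e_k\rangle,\qquad K|e_k\rangle=-\sum_lR_{kl}|e_l\rangle.$$

Inserting (18) into (15) gives the main result.

**Result 2.** *Let assumptions 1–4 hold, with no restriction on the size of $H_Q$ or $V$. For every $0<\theta'<\theta$ there is a finite, possibly empty, matrix $R$ whose eigenvalues have real parts in $(0,\theta']$, such that for every heating history and every $X\in\mathcal P$*

$$\langle X\rangle_t=\omega_{\rm eq}(X)+x(X)\cdot y(t)+O(e^{-\theta't}),\qquad\frac{dy}{dt}=-R\,y.\tag{19}$$

*The history enters only through $y(0)$ and the remainder. In particular there is a rate $\gamma>0$, independent of $X$ and of the history, with*

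$$|\langle X\rangle_t-\omega_{\rm eq}(X)|\le C\,\|\xi_\omega\|\,\big\||X\rangle\big\|\,e^{-\gamma t}.\tag{20}$$

Equation (19) gives the delay time of [1] a precise meaning. Suppose that one real, simple eigenvalue $\gamma_1<\theta'$ of $R$ has a smaller real part than all others. The leading deviation from equilibrium is then $x_1(X)\,y_1(0)\,e^{-\gamma_1t}$. Two histories with amplitudes $y_1(0)$ and $\tilde y_1(0)$ of equal sign give the same late-time curves up to the shift $\gamma_1^{-1}\ln(y_1(0)/\tilde y_1(0))$. This shift is common to all observables with $x_1(X)\neq0$.

Exponential relaxation is also stable. For large $t_0$, the spectrum of $U(t_0)$ consists of the simple eigenvalue $1$ and a part inside the circle of radius $1/2$. This persists under small changes of $K_1$ in norm which keep $K_1|0\rangle=0$. Two consequences follow.

- For $d_0=d$, compactness shows that one rate $\gamma$ serves all $H_Q$ in any bounded set.
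- The components of the medium may be given slightly different temperatures and chemical potentials, since the weights in (10) then change only slightly on ${\rm Im}\,E=\theta$. The quarks converge exponentially to a steady state independent of the history.

For the present media and small bias, the second statement provides the steady state of a strongly correlated system, whose existence is listed as an open problem in [6].

## 6. Comparison with the Boltzmann equation

For $H_Q=m\,c^\dagger c$ with $m\ge0$, the cutoff can be removed and the equation of motion is solvable [18]. Let $\Gamma_a(t)=\lambda_a^2(t)\,gT_a$ for $a=i,f$, and $\Gamma_t=\Gamma_i(t)+\Gamma_f(t)$. Let $n_a$ be the Fermi function at temperature $T_a$. With only the cold medium coupled before $t=-\Lambda$,

$$c(t)=-i\sum_a\int_{-\infty}^tds\;e^{-im(t-s)-\int_s^t\Gamma}\,\eta_a(s),$$

$$\langle\eta_a^\dagger(s')\eta_b(s)\rangle=\frac{\delta_{ab}}{\pi}\sqrt{\Gamma_a(s)\Gamma_a(s')}\int dE\,n_a(E)\,e^{-iE(s-s')}.$$

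The occupation number $N(t)=\langle c^\dagger c\rangle_t$ is therefore

$$N(t)=\sum_a\int d\epsilon\,F_a(t,\epsilon)\,n_a(m+\epsilon),\qquad F_a=\frac1\pi\left|\int_{-\infty}^tds\,\sqrt{\Gamma_a(s)}\,e^{-i\epsilon s-\int_s^t\Gamma}\right|^2.\tag{21}$$

By Parseval's identity, replacing $n_a(m+\epsilon)$ with $n_a(m)$ gives exactly the solution of

$$\frac{dN^B}{dt}=-2\sum_a\Gamma_a(t)\,\big(N^B-n_a(m)\big).$$

For $\Lambda=0$ this is the Boltzmann equation of [1]. Now $F_a$ is non-negative and even in $\epsilon$, while

$$\frac{n_a(m+\epsilon)+n_a(m-\epsilon)}2=\frac12-\frac12\,\frac{\sinh(m/T_a)}{\cosh(m/T_a)+\cosh(\epsilon/T_a)}\ \ge\ n_a(m).$$

It follows that, for every coupling and every heating history,

$$N(t)\ge N^B(t).\tag{22}$$

The parameters of [1] are $g=0.12$, $T_i=1$ MeV, $T_f=200$ MeV and $m=10$ MeV. For sudden heating, the exact occupation number thus reaches $(1-e^{-2})\,n_f(m)$ no later than the Boltzmann time of 8.2 fm/c.

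The longer time found in [1] belongs to a different quantity. The distribution function $N_{XP}$ used there is the ratio of the Wigner transforms of $\langle c^\dagger(t_2)c(t_1)\rangle$ and of the anticommutator, taken at $E=m$. If the energy dependence of $n_a$ is neglected, as in [1], the noise is white and

$$\langle c^\dagger(t_2)c(t_1)\rangle=N^B\big(\min(t_1,t_2)\big)\,e^{-im(t_1-t_2)-\left|\int_{t_2}^{t_1}\Gamma\right|}.$$

The anticommutator is the same expression without $N^B$.

Take $\Lambda=0$ and $T_i\to0$, and put $\Gamma=gT_f$ and $z=2\Gamma t>0$. At $E=m$, the two integrals over $t_1-t_2$ equal $2n_f(m)[1-(1+z)e^{-z}]/\Gamma$ and $2(1+e^{-z})/\Gamma$. Their ratio is

$$N_{XP}\big|_{E=m}=n_f(m)\left(1-\frac{2+z}{1+e^z}\right).\tag{23}$$

The bracket reaches $1-e^{-2}$ at $z\approx3.72$, or $t\approx15.3$ fm/c. This is close to the 14.7 fm/c obtained in [1] from the Lorentzian ansatz. The on-shell ratio lags because it averages $N^B$ over earlier times. In the same approximation, the occupation number itself equals $N^B(t)$.

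## 7. Discussion and Conclusion

In the model considered here, memory cannot prevent thermalization or make it slower than exponential. This holds for arbitrary quark–quark interactions, arbitrary coupling to the medium and every positive temperature. Given a width without zeros, the only obstruction is a quark operator which the medium never reaches. Algebraic conditions of this type are known for Markovian master equations [19]. Result 1 shows that such a condition is necessary and sufficient for the exact dynamics.

The kinetic equation (19) involves neither quasi-particles nor a gradient expansion. For a cutoff above $\pi T$, its error decays at any chosen rate below $\pi T$. At $T=200$ MeV this scale is 0.31 fm/c. All longer-lived memory is carried by finitely many variables. Expansions of this form were previously established at small coupling [3,4].

The proof does not give numerical values for $\gamma$, for the prefactors or for the size of $R$. It does not show that they are uniform in the number of modes or in the cutoff, and the strictly constant width has been treated only without quark–quark interactions. As in [1], the gluons enter through a prescribed self energy. A dynamical gluon field and an infinite plasma remain open problems.
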